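# Isomorphic rigidity of preduals of semifinite von Neumann algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M,N$ be II$_1$ factors with separable preduals. We prove that if $M_*$ is isomorphic, merely as a Banach space, to a subspace of $N_*$, then $M$ or $M^{\rm op}$ embeds into an amplification of $N$. More generally, if a separable semifinite predual embeds isomorphically into a properly infinite predual, then it embeds isometrically. No amenability or complete boundedness is assumed. In particular, the predual of a free group factor does not embed into that of any injective algebra, and there is a II$_\infty$ factor determined among all factors by the Banach isomorphism class of its predual.

## 1. Introduction

How much of a von Neumann algebra $M$ can be read from the Banach space $M_*$? Martín and Ueda [MU] showed that the geometry of its unit ball detects diffuseness and type III$_1$ phenomena. Their remaining question was settled for separable preduals by Marrakchi and Vaes [MV]. These are isometric results, as is Kirchberg's theorem [K] that an isometric embedding of preduals yields a Jordan embedding with expectation. For the *isomorphic* structure, the main known results are the following.

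- Haagerup, Rosenthal and Sukochev [HRS] proved that the trace class $S_1$ does not embed into the predual of a finite algebra. They classified the separable preduals of hyperfinite semifinite algebras.
- Haagerup and Musat [HM] classified separable preduals of properly infinite hyperfinite algebras up to completely bounded isomorphism.
- Huang and Sukochev [HS] proved that a type III predual never embeds isomorphically into a semifinite predual.
- Gao, Huang and Zhu [GHZ] classified separable preduals and $L_p$-spaces of hyperfinite type III algebras up to Banach isomorphism.

These results either separate types or concern hyperfinite algebras, where one can average over compact unitary groups. To my knowledge it was not known even whether $L(\mathbb F_2)_*$ is isomorphic to $R_*$, where $R$ is the hyperfinite II$_1$ factor. We treat all semifinite algebras with separable predual.

Put $N^\infty=N\bar\otimes B(\ell_2)$. Write $M\preceq N$ if $M$ is $*$-isomorphic to the range of a faithful normal conditional expectation on a corner of $(N\oplus N^{\rm op})^\infty$. For Banach spaces, $X\hookrightarrow Y$ means that $X$ is isomorphic to a subspace of $Y$.

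**Theorem A.** *Let $M$ be a type II$_1$ algebra with separable predual and faithful normal tracial state $\tau$, and let $N$ be any von Neumann algebra. Suppose a bounded linear map $T:L_1(M,\tau)\to N_*$ satisfies*
$$\inf\{\|Tw\|: w\in M\text{ unitary}\}>0 .$$
*Then $Mz\preceq N$ for some nonzero central projection $z$.*

**Theorem B.** *Let $M$ be semifinite with separable predual, and let $N$ be arbitrary. The following are equivalent.*

1. *$M_*\hookrightarrow (N^\infty)_*$.*
2. *$M_*$ is isometric to a $1$-complemented subspace of $(N^\infty)_*$.*
3. *$M\preceq N$.*

*For II$_1$ factors $M,N$, these hold if and only if $M$ or $M^{\rm op}$ embeds into an amplification $N^t$, $0<t<\infty$.*

**Corollary C.**

1. *If $M$ is semifinite with separable predual, $N$ is injective and $M_*\hookrightarrow N_*$, then $M$ is injective. Thus amenability of a countable group is a Banach isomorphism invariant of its Fourier algebra, and $R$ is the only factor whose predual is isomorphic to $R_*$.*
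2. *For properly infinite semifinite $M,N$ with separable preduals, $M_*$ and $N_*$ are isomorphic if and only if each embeds into the other, if and only if $M\preceq N$ and $N\preceq M$.*
3. *There are continuum many II$_1$ factors with separable preduals, none of which embeds isomorphically into another.*
4. *There is a II$_\infty$ factor $M$ with separable predual such that every factor whose predual is isomorphic to $M_*$ is $*$-isomorphic to $M$.*
5. *A II$_1$ factor $M$ with separable predual embeds into $R^\omega$ if and only if the finite-dimensional subspaces of $M_*$ embed into $S_1$ with uniformly bounded distortion.*

Type III algebras $M$, and $L_p$-spaces with $p\neq1$, are not treated here.

**Method.** We average $T$ with a mean on the unitary group that is only stationary for a random walk. This produces a non-unitary representation. Boundedness on $L_1$ forces the positive and negative powers of a unitary to behave alike (§3). We construct unitaries whose positive powers "end in $a$" and whose negative powers "end in $1$" (§2), and deduce that the representation is asymptotically unitary along the walk (§4). The noncommutative Grothendieck inequality prevents the walk from escaping to infinity (§5). What remains is an embedding of $M$ (§6).

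Averaging without amenability goes back, for completely bounded maps, to Christensen and Sinclair [CS]. I recall the idea of testing harmonic maps on long, asymptotically free random words from the work [O] on Hochschild cohomology. The last step follows Popa's intertwining argument [P]. No result of these three papers is used.

Throughout §§2–6, $M,N,T$ are as in Theorem A. Inner products are linear in the first variable.

## 2. Random unitaries with two prescribed ends

Let $Z$ be the centre of $M$, $E_Z$ the centre-valued trace, and $\mathcal U$ the unitary group. We let $M$ act on $L_2(M)$ on the left. Fix a countable $\|\cdot\|_2$-dense subgroup $\Gamma\subset\mathcal U$ such that:

- $i1\in\Gamma$, and $\Gamma\cap Z$ generates $Z$;
- for every $l\ge1$ there is a projection $f$ with $E_Z(f)=1/l$ and $2f-1\in\Gamma$.

Fix a probability measure $\mu$ with support $\Gamma$ and $\mu(g)=\mu(g^*)=\mu(ig)$. Let $G_n=g_n\cdots g_1$, where the $g_j$ are independent with law $\mu$. Then $G_n$, $G_n^*$ and $iG_n$ have the same law. Call $A\in B(L_2(M))$ *harmonic* if $A=\sum_g\mu(g)\,g^*Ag$.

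**Lemma 1.** *Let $y\in M$.*

(a) *$\mathbb E(G_n^*yG_n)\to E_Z(y)$ in $\|\cdot\|_2$.*

(b) *$\mathbb E\|E_Z(G_ny)\|_2^2\to0$.*

(c) *A harmonic $A$ commutes with $Z$, and for $x,x'\in\operatorname{span}(Z\Gamma)$ and $\xi,\xi'\in L_2(M)$,*
$$\mathbb E\langle AxG_n\xi,\,x'G_n\xi'\rangle\to\langle AE_Z(x'^*x)\xi,\xi'\rangle .$$

*Proof.* In any unitary representation of $\Gamma$, the $\mu$-average is self-adjoint with spectrum in $[-1+2\mu(1),1]$. Its powers therefore converge strongly to the projection onto the invariant vectors. Applied to conjugation on $L_2(M)$, this gives (a).

For (b), use conjugation on the tracial $L_2$-space of the basic construction $\langle M,e_Z\rangle=Z'$, which is of type I. A nonzero invariant vector would give a nonzero projection $p\in M'$ that is finite in $Z'$. The finite type I algebra $pZ'p$ would then contain the type II$_1$ algebra $Mp$, which is impossible. Hence $\mathbb E(G_n^*e_ZG_n)\to0$ in $L_2$, and thus strongly. This is (b).

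For (c), $\xi_n=G_n^*AG_n\xi$ is a bounded Hilbert space valued martingale, so it converges in mean square. Therefore
$$\sum_g\mu(g)\,\mathbb E\|[A,g]G_n\xi\|^2=\mathbb E\|\xi_{n+1}-\xi_n\|^2\to0 .$$
For central $g$ we have $\mathbb E\,G_n^*[A,g]G_n\xi=[A,g]\xi$, so $A$ commutes with $Z$. It follows that $\mathbb E\|[A,x]G_n\xi\|^2\to0$. The left side in (c) is thus
$$\mathbb E\langle G_n^*x'^*xG_n\,\xi_n,\xi'\rangle+o(1).$$
Replacing $\xi_n$ by $\xi_l$, with $l$ large and fixed, causes an error that is small uniformly in $n\ge l$. Now condition on $g_1,\dots,g_l$, apply (a), and use $\mathbb E\xi_l=A\xi$. ∎

**Proposition 2.** *Let $a\in\Gamma$, $j\ge1$, $\varepsilon>0$, and let $\mathfrak A$ be a finite set of harmonic operators. There is a countably valued random unitary $u\in M$ such that, for $A\in\mathfrak A$ and $1\le n\le j$,*
$$|\mathbb E\langle Au^n,u^n\rangle-\langle Aa,a\rangle|<\varepsilon,\qquad |\mathbb E\langle Au^{-n},u^{-n}\rangle-\langle A1,1\rangle|<\varepsilon .$$

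*Proof.* We may assume that $\mathfrak A$ contains the identity.

*Step 1: a free model.* Let $\widehat M=M*_ZQ_1*_ZQ_2*_Z\cdots$, where $Q_l=Z\bar\otimes L(\mathbb Z)$ has canonical Haar unitary $\gamma_l$. Put $M_l=W^*(M,\gamma_1,\dots,\gamma_l)$. Let $\mathcal Y$ be the span of the reduced words whose last letter lies in some $Q_l\ominus Z$.

The space $(Z+\mathcal Y)M$ spans a dense subspace of $L_2(\widehat M)$, and $E_M(y'^*y)\in Z$ for $y,y'\in Z+\mathcal Y$. Hence $L_2(\widehat M)=\overline{(Z+\mathcal Y)}\otimes_ZL_2(M)$. A harmonic $A$ commutes with $Z$, so
$$\widehat A(y\xi)=y\,A\xi\qquad(y\in Z+\mathcal Y,\ \xi\in L_2(M))$$
defines an operator of norm at most $\|A\|$. It commutes with the projections onto $L_2(M_l)$ and with the automorphisms $\gamma_l\mapsto i\gamma_l$.

Let $\gamma=\gamma_l^{\pm1}$, and let $x,x',\xi,\xi'$ belong to the $*$-algebra generated by $M,\gamma_1,\dots,\gamma_{l-1}$. Then $\widehat A(x\gamma\xi)=x\gamma\widehat A\xi$ and $E_{M_{l-1}}(\gamma^*x\gamma)=E_Z(x)$. Consequently
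$$\langle\widehat Ax\gamma\xi,\,x'\gamma\xi'\rangle=\langle\widehat AE_Z(x'^*x)\xi,\xi'\rangle.\tag{1}$$

*Step 2: pair moments.* Let $G^{(1)},\dots,G^{(k)}$ be independent with laws $\mu^{*n_1},\dots,\mu^{*n_k}$. A *word* is a product of elements of $\Gamma$ and letters $(G^{(l)})^{\pm1}$. Consider an expression built from words,
$$\Phi=\langle A\,E_Z(W_1)\cdots E_Z(W_r)\,W,\ W'\rangle,$$
in which each index $l$ occurs, in total, twice or not at all. Define $\widehat\Phi$ by replacing $A,G^{(l)}$ with $\widehat A,\gamma_l$. We claim that
$$\lim_{n_1\to\infty}\cdots\lim_{n_k\to\infty}\mathbb E\Phi=\widehat\Phi.\tag{2}$$

Assume that $G=G^{(k)}$ occurs. Fix the other letters and let $n_k\to\infty$. If replacing $G$ by $iG$ changes the sign of $\Phi$, both sides of (2) vanish. Otherwise there are three cases.

- Some $W_s$ contains $G^{\pm1}$ exactly once. Then $\mathbb E\Phi\to0$ by Lemma 1(b) and traciality of $E_Z$, and $\widehat\Phi=0$.
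- One word contains a subword $G^{\mp1}yG^{\pm1}$. By Lemma 1(a), it is replaced in the limit by $E_Z(y)$. The same replacement leaves $\widehat\Phi$ unchanged: the other words lie in $M_{k-1}$, so we may apply $E_{M_{k-1}}$ to this one.
- $W=xG^{\pm1}\xi$ and $W'=x'G^{\pm1}\xi'$, with equal exponents. Then Lemma 1(c) and (1) transform $\Phi$ and $\widehat\Phi$ in the same way.

In the last two cases we obtain an expression of the same form without the index $k$. Induction and dominated convergence prove (2).

*Step 3: a central limit.* For each $k$, use (2) to choose $n_1,\dots,n_k$ so that $|\mathbb E\Phi-\widehat\Phi|\le1/k$ whenever $A\in\mathfrak A$, $r=0$, and $W,W'$ have length at most $k$ in $a^{\pm1}$ and the letters. Put
$$S_k=(2k)^{-1/2}\sum_{l\le k}\big(G^{(l)}+G^{(l)*}\big),\qquad \widehat S_k=(2k)^{-1/2}\sum_{l\le k}(\gamma_l+\gamma_l^*).$$
For $A\in\mathfrak A$ and noncommutative polynomials $P,P'$,
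$$\mathbb E\langle AP(S_k,a,a^*),P'(S_k,a,a^*)\rangle-\langle\widehat AP(\widehat S_k,a,a^*),P'(\widehat S_k,a,a^*)\rangle\to0.\tag{3}$$
To see this, expand a pair of monomials of total degree $d$ in $S_k$. Each term has weight $(2k)^{-d/2}$. Terms in which an index occurs exactly once vanish on both sides, by sign symmetry. Of the other terms, only $O(k^{(d-1)/2})$ have an index occurring three or more times. The remaining $O(k^{d/2})$ terms agree within $1/k$.

The law of $\widehat S_k$ is a rescaled Kesten law. It is atomless, supported in $[-2,2]$, and tends to the semicircle law $\sigma$. Put $\chi(t)=\exp(2\pi i\,\sigma((-\infty,t]))$. The distribution functions converge uniformly, so $\chi(\widehat S_k)$ is within $o(1)$ in norm of a Haar unitary $v_k\in W^*(\gamma_1,\dots,\gamma_k)$.

By (3), the mean spectral law of $S_k$ converges to $\sigma$ in moments. Thus, for every polynomial $p$,
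$$\mathbb E\tau\big(|\chi(S_k)-p(S_k)|^{2j}\big)\to\int|\chi-p|^{2j}\,d\sigma,$$
and likewise for $\widehat S_k$. The integral can be made arbitrarily small. Put $u_k=\chi(S_k)a$ and $\widehat u_k=v_ka$. Hölder's inequality and (3) give
$$\mathbb E\langle Au_k^{n},u_k^{n}\rangle-\langle\widehat A\widehat u_k^{\,n},\widehat u_k^{\,n}\rangle\to0\qquad(|n|\le j).$$

Finally, for $n\ge1$ we have $\widehat u_k^{\,n}=ya$ and $\widehat u_k^{\,-n}=y'$, where $y,y'$ are unitaries in the $L_2$-closure of $\mathcal Y$. Indeed, write $a=E_Z(a)+(a-E_Z(a))$ and use that all nonzero powers of $v_k$ are centred. Hence $\widehat A\widehat u_k^{\,n}=yAa$ and $\widehat A\widehat u_k^{\,-n}=y'A1$. The free values are therefore $\langle Aa,a\rangle$ and $\langle A1,1\rangle$. Take $u=u_k$ with $k$ large. ∎

## 3. Two estimates in the core

Normalize $\|T\|\le1$. We may assume that $N_*$ is separable. Indeed, choose a normal state $\psi$ whose support $s$ carries the separable range of $T$, and a countable subset of the unit ball of $sNs$ that norms this range. The $\sigma^\psi$-orbits of this set generate an algebra with separable predual, onto which $sNs$ has a faithful normal expectation. Replace $N$ by that algebra.

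Let $C\supset N$ be the continuous core, with trace $\operatorname{Tr}$ and dual action $\theta$. Thus $\operatorname{Tr}\circ\,\theta_t=e^{-t}\operatorname{Tr}$ and $C^\theta=N$. Identify $N_*$ with Haagerup's space $L_1(N)$ of $\operatorname{Tr}$-measurable $h$ with $\theta_t(h)=e^{-t}h$ [Te]. Norms in $L_1(N)$ and $L_2(N)$ carry no subscript, while $\|\cdot\|_p$ always denotes a tracial norm. Write $s_t(\cdot)$ for generalized singular values [FK]. We use two standard facts:
$$s_t(h)=\frac{\|h\|}{t},\qquad\quad \|bf(h)\|_2^2\le\|b\|^2\int_0^\infty|f(t)|^2\,\frac{dt}{t}.\tag{4}$$
The first holds for $h\in L_1(N)$. The second holds for $h\in L_1(N)_+$, $b\in L_2(N)$ and bounded Borel $f$ with $f(0)=0$. It follows from $\operatorname{Tr}(bcb^*)=\langle b^*b,\int\theta_t(c)\,dt\rangle$, applied to $c=|f|^2(h)$.

For $y=v|y|\in L_2(C)$ and $K>0$, put
$$y^K=v\min(|y|,K),\qquad \phi_K(y)=\|y^K\|_2^2=\int_0^\infty\min(s_t(y),K)^2\,dt .$$
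The element $y^K$ is the point nearest to $y$ among the elements of $L_2(C)$ of operator norm at most $K$.

**Lemma 3.** *There is $D\in L_1(N)_+$ such that, with $d=(1+D)^{-1}$, the map $V(x)=d\,T(x)\,d$ has the following properties.*

(a) *$\|V(x)\|_2^2\le2\|x\|_2^2$ for $x\in M$.*

(b) *$\inf_{w\in\mathcal U}\phi_1(V(w))>0$.*

(c) *For every projection $e\in M$ and $\delta>0$ there is a projection $F\in C$ with $\operatorname{Tr}F\le2\tau(e)/\delta$ and $\|F^\perp V(x)F^\perp\|_2^2\le2\delta\|x\|_2^2$ for all $x\in Me$.*

*Proof.* The little Grothendieck inequality [H] states that a normal operator $S$ from $N$ to a Hilbert space satisfies $\|Sy\|^2\le\|S\|^2(\psi_1(y^*y)+\psi_2(yy^*))$ for some normal states $\psi_1,\psi_2$. Apply it to the adjoint of $T:L_2(M)e\to N_*$, a map of norm at most $\tau(e)^{1/2}$. By Hilbert space duality we obtain $h_e\in L_1(N)_+$, with $\|h_e\|\le2\tau(e)$, such that each $x\in Me$ admits a decomposition
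$$T(x)=bh_e^{1/2}+h_e^{1/2}b',\qquad b,b'\in L_2(N),\quad\|b\|^2+\|b'\|^2\le\|x\|_2^2.\tag{5}$$
Put $D=h_1$. Then (a) follows from (4) with $f(t)=t^{1/2}/(1+t)$.

For (b), let $p=1_{[0,1]}(D)$, so that $\operatorname{Tr}p^\perp\le2$. Then
$$\|Tw\|/5=s_5(Tw)\le s_1(p\,T(w)\,p)\le4s_1(V(w)).$$

For (c), let $F_0=1_{(\delta,\infty)}(h_e)$ and let $F$ be the left support of $dF_0$. Then $\operatorname{Tr}F\le\operatorname{Tr}F_0\le2\tau(e)/\delta$, and $F^\perp dF_0=0=F_0dF^\perp$. In computing $F^\perp V(x)F^\perp$ from (5), we may therefore replace $h_e^{1/2}$ by $h_e^{1/2}F_0^\perp$. Now apply (4). ∎

Let $\mathcal D=C\odot M\odot C$ be the algebraic tensor product, with $M$ acting by left multiplication on the middle factor. Extend $V$ linearly by $V(c\otimes x\otimes c')=cV(x)c'$. The next lemma is a noncommutative form of a consequence of Wiener's lemma: the Fourier coefficients of a measure have the same mean square at $+\infty$ and at $-\infty$.

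**Lemma 4.** *For every $\zeta\in\mathcal D$ there is $\beta>0$ such that, for all $w,u\in\mathcal U$, $K,L>0$ and $j\ge1$,*
$$\sum_{n=1}^j\frac1n\Big(\phi_K(V(wu^n\zeta))-\phi_L(V(wu^{-n}\zeta))-\frac{2\beta K^2}{L}\Big)\le8\beta L .$$

*Proof.* Write $\zeta=\sum_kc_k\otimes x_k\otimes c_k'$. By continuity we may assume that $u=\sum_l\lambda_lp_l$ has finite spectrum. By polar decomposition,
$$T(wp_lx_k)=b_{lk}b'_{lk},\qquad b_{lk},b'_{lk}\in L_2(N),\quad \|b_{lk}\|^2=\|b'_{lk}\|^2\le\tau(p_l)\|x_k\| .$$
For $\alpha=(l,k)$ put $\lambda_\alpha=\lambda_l$, $A_\alpha=c_kdb_{lk}$ and $B_\alpha=b'_{lk}dc_k'$. Then
$$y_n:=V(wu^n\zeta)=\sum_\alpha\lambda_\alpha^nA_\alpha B_\alpha .$$
Let $P=\sum A_\alpha A_\alpha^*$ and $Q=\sum B_\alpha^*B_\alpha$. Summing first over $l$ and using (4), we get $s_t(P),s_t(Q)\le\beta/t$, where $\beta$ depends only on $\zeta$.

Put $e=1_{[0,L]}(P)$, $e'=1_{[0,L]}(Q)$ and $z_n=ey_ne'$. Then $\|z_n\|_\infty\le L$, and $e^\perp,e'^\perp$ have trace at most $\beta/L$. Thus $s_{t+2\beta/L}(y_n)\le s_t(z_n)\le\min(s_t(y_n),L)$, which gives
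$$\phi_K(y_n)-2\beta K^2/L\le\|z_n\|_2^2\le\phi_L(y_n).\tag{6}$$
Moreover $\|z_n\|_2^2=\sum_{\alpha,\alpha'}(\lambda_\alpha\bar\lambda_{\alpha'})^n\,t_{\alpha\alpha'}$, where $t_{\alpha\alpha'}=\operatorname{Tr}\big((A_{\alpha'}^*eA_\alpha)(B_\alpha e'B_{\alpha'}^*)\big)$. By Cauchy–Schwarz,
$$\sum|t_{\alpha\alpha'}|\le\|ePe\|_2\,\|e'Qe'\|_2\le\int_0^\infty\min(L,\beta/t)^2\,dt=2\beta L .$$
Since $|\sum_{n\le j}\sin(nt)/n|\le2$ for all $j$ and $t$, we obtain $\sum_{n\le j}(\|z_n\|_2^2-\|z_{-n}\|_2^2)/n\le8\beta L$. Combine this with (6). ∎

## 4. A minimal stationary limit

A *mean* is a state $m$ on $\ell_\infty(\mathcal U)$. Let $\mathcal K_m$ be the Hilbert space obtained from the bounded functions $y:\mathcal U\to L_2(C)$ with the inner product $m(w\mapsto\langle y_w,y'_w\rangle)$. Let $\mathcal B_K\subset\mathcal K_m$ be the closure of the set of functions with $\sup_w\|y_w\|_\infty\le K$. Let $\Pi_m$ be the projection onto the subspace $\mathcal H_m=\overline{\bigcup_K\mathcal B_K}$. Pointwise left and right multiplication by $C$ preserve $\mathcal H_m$, so they commute with $\Pi_m$.

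The pointwise truncation $y^K$ is the point of $\mathcal B_K$ nearest to $y$, hence also the one nearest to $\Pi_my$. Therefore $y^K\to\Pi_my$ as $K\to\infty$. For $\zeta\in\mathcal D$ define
$$\iota_m(\zeta)=\Pi_m\big(w\mapsto V(w\zeta)\big),\qquad q_m(\zeta)=\|\iota_m(\zeta)\|^2=\sup_K\,m\big(w\mapsto\phi_K(V(w\zeta))\big).\tag{7}$$
Thus $q_m$ is a positive quadratic form, and $m\mapsto q_m(\zeta)$ is weak\* lower semicontinuous.

For a countably supported probability measure $\nu$ on $\mathcal U$, put $(m*\nu)(f)=\sum_g\nu(g)\,m(w\mapsto f(wg))$. Monotone convergence gives
$$q_{m*\nu}(\zeta)=\sum_g\nu(g)\,q_m(g\zeta).\tag{8}$$
Let $\nu_n=\frac1n\sum_{l=1}^n\mu^{*l}$, and write $\mathbb E_n$ for the average over $g$ with law $\nu_n$. Call $m$ *stationary* if $m*\mu=m$. For any mean $m'$, every cluster point of $m'*\nu_n$ is stationary. The stationary means therefore form a nonempty compact set.

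Put $\mathbf 1=1\otimes1\otimes1$, and **fix a stationary mean $m$ that minimizes $q_m(\mathbf 1)$**. Write
$$\iota=\iota_m,\qquad X=\overline{\iota(\mathcal D)},\qquad \eta(x)=\iota(x\mathbf 1),\qquad\eta=\eta(1).$$
Lemma 3(b) gives $\eta\neq0$. By stationarity and (8), $q_m(\zeta)=\sum_g\mu(g)q_m(g\zeta)$. This has two consequences.

- For $\zeta,\zeta'\in\mathcal D$, the form $(x,x')\mapsto\langle\iota(x\zeta),\iota(x'\zeta')\rangle$ is given by a harmonic operator on $L_2(M)$. It is bounded by Lemma 3(a).
- The formula $\Lambda_g\iota(\zeta)=\iota(g\zeta)$ defines a representation of $\Gamma$ on $X$, with $\|\Lambda_g\|^2\le1/\mu(g)$. It commutes with both actions of $C$.

**Proposition 5.** *For every $a\in\Gamma$, $\ \mathbb E_n\|(1-\Lambda_a^*\Lambda_a)\eta(g)\|^2\to0$.*

*Proof.* Given a finite set $\mathcal F\subset\mathcal D$ and $j\ge1$, apply Proposition 2, with $\varepsilon=1/j$, to the operators of the forms $x\mapsto q_m(x\zeta)$, $\zeta\in\mathcal F$. Let $\nu^\pm$ be the law of $u^{\pm n}$, where $n\in\{1,\dots,j\}$ is chosen independently of $u$ with probability proportional to $1/n$. Along a common subnet of the pairs $(\mathcal F,j)$, the means $m*\nu^\pm$ converge to means $m^\pm$. By (8) and lower semicontinuity,
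$$q_{m^+}(\zeta)\le q_m(a\zeta),\qquad q_{m^-}(\zeta)\le q_m(\zeta)\qquad(\zeta\in\mathcal D).$$
Since $\sum1/n$ diverges, Lemma 4 gives
$$m^+\big(\phi_K(V(\cdot\,\zeta))\big)\le m^-\big(\phi_L(V(\cdot\,\zeta))\big)+2\beta K^2/L .$$
Letting $L\to\infty$ and then $K\to\infty$ yields $q_{m^+}\le q_{m^-}$. Applying Lemma 4 to $u^{-1}$ gives the reverse inequality. Hence $q_{m^-}(\zeta)=\langle B\iota(\zeta),\iota(\zeta)\rangle$ for an operator $B$ on $X$ with
$$0\le B\le1,\qquad B\le\Lambda_a^*\Lambda_a .$$

Every cluster point of $m^-*\nu_n$ is stationary. Minimality of $m$ and lower semicontinuity therefore give
$$\liminf_n\,\mathbb E_n\langle B\eta(g),\eta(g)\rangle=\liminf_n\,q_{m^-*\nu_n}(\mathbf 1)\ge\|\eta\|^2 .$$
On the other hand $\mathbb E_n\|\eta(g)\|^2=\|\eta\|^2$, and $\mathbb E_n\|\Lambda_a\eta(g)\|^2\to\|\eta\|^2$ by Lemma 1(c). So $\mathbb E_n\langle S\eta(g),\eta(g)\rangle\to0$ for each of the positive operators $S=1-B$ and $S=\Lambda_a^*\Lambda_a-B$. It follows that $\mathbb E_n\|S\eta(g)\|^2\to0$ for both. Subtract. ∎

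## 5. The walk does not escape

Let $J=C\cap L_1(C,\operatorname{Tr})$. For $\xi,\xi'\in\mathcal H_m$ there are unique elements $\langle\xi,\xi'\rangle_r$ and $\langle\xi,\xi'\rangle_\ell$ of $L_1(C,\operatorname{Tr})$, of norm at most $\|\xi\|\|\xi'\|$, such that
$$\operatorname{Tr}(\langle\xi,\xi'\rangle_r\,c)=\langle\xi c,\xi'\rangle,\qquad \operatorname{Tr}(\langle\xi,\xi'\rangle_\ell\,c)=\langle c\xi,\xi'\rangle\qquad(c\in J).$$
Indeed, for $\xi,\xi'\in\mathcal B_K$ the right sides are bounded both by $K^2\|c\|_1$ and by $\|\xi\|\|\xi'\|\|c\|_\infty$. In that case the elements exist and have operator norm at most $K^2$. The general case follows by density. Put $[\xi,\xi']=\langle\xi,\xi'\rangle_r+\langle\xi,\xi'\rangle_\ell$.

**Proposition 6.** *There is $\xi\in X$ with $\limsup_n\mathbb E_n\|[\eta(g),\xi]\|_1>0$.*

*Proof.* Suppose not. Fix $\delta>0$ and $t=1/l\le\delta/2$. Take a projection $f$ with $E_Z(f)=t$ and $h=2f-1\in\Gamma$. Put $\xi(g)=\eta(fg)=\frac12(1+\Lambda_h)\eta(g)$, so that $\|\xi(g)\|^2\le2$. Since $\Lambda_h$ commutes with both actions of $C$, our assumption gives
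$$\mathbb E_n\|[\xi(g),\xi']\|_1\to0\qquad(\xi'\in X).\tag{9}$$
Lemma 1(c) gives
$$\mathbb E_n\|\xi(g)\|^2\to t\|\eta\|^2,\qquad \mathbb E_n\operatorname{Tr}([\xi(g),\xi(g)]c)\to t\operatorname{Tr}([\eta,\eta]c)\quad(c\in J).\tag{10}$$

*Uniform truncation.* Let $\Delta_K(g)=\operatorname{dist}(\eta(g),\mathcal B_K)^2$. With $y_w=V(wg)$ we have
$$\Delta_K(g)=\|y-y^K\|^2-\|y\|^2+\|\Pi_my\|^2 .$$
Applying stationarity to each term gives $\Delta_K(g)=\sum_{g'}\mu(g')\Delta_K(g'g)$. Hence $\mathbb E_n\Delta_K(g)=\Delta_K(1)$, which tends to $0$ as $K\to\infty$. Also $\Delta_K(hg)\le\Delta_K(g)/\mu(h)$.

Fix $\varepsilon>0$. Let $\xi_K(g)$ be the point of $\mathcal B_K$ nearest to $\xi(g)$, and put $Y(g)=[\xi_K(g),\xi_K(g)]$. For $K$ large enough,
$$\sup_n\mathbb E_n\|[\xi(g),\xi(g)]-Y(g)\|_1\le\varepsilon,\qquad\|Y(g)\|_2^2\le8K^2 .\tag{11}$$
Along a subsequence, $\mathbb E_nY(g)$ converges weakly in $L_2(C)$ to some $Y_\infty$. By (10) and (11), every projection $F$ of finite trace satisfies
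$$\operatorname{Tr}(FY_\infty)\le t\operatorname{Tr}(F[\eta,\eta])+\varepsilon.\tag{12}$$

*A random element with small support.* Take an integer $r\ge(32K^2+1)/\varepsilon^2$. Choose $n_1<\dots<n_r$ successively in the subsequence, and independent $g_k$ with laws $\nu_{n_k}$. By (9), (10) and weak convergence, we can arrange that $\mathbb E\|\xi(g_k)\|^2\ge t\|\eta\|^2-\varepsilon$ for all $k$, and that for $j<k$
$$\mathbb E\|[\xi(g_k),\xi(g_j)]\|_1\le\varepsilon/r,\qquad|\langle\mathbb EY(g_k)-Y_\infty,\ \mathbb EY(g_j)-Y_\infty\rangle|\le1/r.\tag{13}$$
Independence then gives
$$\mathbb E\Big\|\frac1r\sum_kY(g_k)-Y_\infty\Big\|_2^2\le\frac{32K^2+1}{r}\le\varepsilon^2.\tag{14}$$
Put $x=r^{-1/2}\sum_kfg_k$. Since $g_k$ and $-g_k$ have the same law, $\mathbb E\|x\|_2^2=t$ and $\mathbb E\|\eta(x)\|^2\ge t\|\eta\|^2-\varepsilon$.

For each value of $x$, the right support $e$ of $x=fx$ has trace at most $t$, and $wx\in Me$ for all $w\in\mathcal U$. Lemma 3(c) provides a projection $F$, depending on $x$, with $\operatorname{Tr}F\le2t/\delta\le1$ and $\|F^\perp\eta(x)F^\perp\|^2\le2\delta\|x\|_2^2$. Therefore
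$$\|\eta(x)\|^2\le\operatorname{Tr}(F[\eta(x),\eta(x)])+2\delta\|x\|_2^2 .$$
Expand $[\eta(x),\eta(x)]=\frac1r\sum_{j,k}[\xi(g_k),\xi(g_j)]$, take expectations, and use (11)–(14). We obtain
$$t\|\eta\|^2\le t\sup\{\operatorname{Tr}(F[\eta,\eta]):\operatorname{Tr}F\le2t/\delta\}+2\delta t+5\varepsilon .$$
Let $\varepsilon\to0$ and divide by $t$. Then let $t\to0$. The supremum tends to $0$ because $[\eta,\eta]$ is integrable. Thus $\|\eta\|^2\le2\delta$ for every $\delta>0$, contradicting $\eta\ne0$. ∎

## 6. Proof of Theorem A

*Step 1: the unitary part.* Put $X_0=\bigcap_{a\in\Gamma}\ker(1-\Lambda_a^*\Lambda_a)$, a $C$-subbimodule of $X$. For $\xi\in X_0$ and $a,g\in\Gamma$,
$$\Lambda_g^*(1-\Lambda_a^*\Lambda_a)\Lambda_g\xi=0,\qquad\text{so }\Lambda_g\xi\in X_0 .$$
It follows that $\Lambda_g^*\xi=\Lambda_g^*\Lambda_g\Lambda_{g^{-1}}\xi=\Lambda_{g^{-1}}\xi$. Hence $X_0$ reduces $\Lambda$, and $\pi=\Lambda|_{X_0}$ is a unitary representation. Let $P_0$ be the projection onto $X_0$.

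For $x\in\operatorname{span}\Gamma$ and $\zeta\in\mathcal D$ we have $\|\pi(x)P_0\iota(\zeta)\|\le\|\iota(x\zeta)\|\le c_\zeta\|x\|_2$. The cyclic representation generated by $P_0\iota(\zeta)$ is therefore contained in $L_2(M)$. These vectors are dense in $X_0$, so $\pi$ extends to a normal $*$-representation of $M$.

The ranges of the operators $1-\Lambda_a^*\Lambda_a$ span a dense subspace of $X\ominus X_0$. By Proposition 5, $\mathbb E_n\|[\eta(g),\xi]\|_1\to0$ for every $\xi\in X\ominus X_0$. Proposition 6 therefore holds with some $\xi\in X_0$, and for at least one of the two summands of $[\cdot,\cdot]$. Suppose that
$$\limsup_n\mathbb E_n\|\langle\pi(g)P_0\eta,\xi\rangle_r\|_1>0.\tag{15}$$
The other case is identical, with $(C^{\rm op},N^{\rm op})$ in place of $(C,N)$.

The right action of $C$ on $\overline{X_0J}$ is normal, since $\langle\cdot,\cdot\rangle_r$ takes values in $L_1(C)$. The projection of $X_0$ onto this subspace commutes with $\pi$ and does not change $\langle\cdot,\cdot\rangle_r$. Let $\eta_1$ be the image of $P_0\eta$ under it.

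*Step 2: from the core to $N$.* The maps $e^{t/2}\theta_t$, applied pointwise, define unitaries $U_t$ on $\mathcal K_m$ that commute with $\Pi_m$. Put $k_t=(1+D)(1+e^{-t}D)^{-1}\in C$. It depends norm-continuously on $t$, and $\theta_t(V(x))=e^{-t}k_tV(x)k_t$. Thus
$$U_t\,\iota(c\otimes x\otimes c')=e^{-t/2}\,\iota\big(\theta_t(c)k_t\otimes x\otimes k_t\theta_t(c')\big).$$
So $U_t$ preserves $X$ and commutes with $\Lambda$. It also preserves $X_0$ and $\overline{X_0J}$, and $t\mapsto U_t\eta_1$ is continuous.

Let $H$ be the closed span of the vectors $\pi(g)(U_t\eta_1)c$, for $g\in\Gamma$, $t\in\mathbb R$, $c\in C$. It is a separable normal $M$-$C$ bimodule. On $H$ the group $U$ is strongly continuous, commutes with $\pi$, and satisfies $U_t(\xi c)=U_t(\xi)\theta_t(c)$.

Let $U^0_t=1\otimes e^{t/2}\theta_t$ on $\ell_2\otimes L_2(C)$. As right $C$-modules,
$$H\oplus(\ell_2\otimes L_2(C))\cong\ell_2\otimes L_2(C).$$
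Under this identification $U_t\oplus U_t^0=v_tU_t^0$, where $(v_t)$ is a continuous unitary cocycle for $\theta\otimes\mathrm{id}$ on $C^\infty$. Every such cocycle of a trace-scaling flow is a coboundary ([CT]; see [T, §XII.1]). After conjugating by a unitary, we may therefore regard $H$ as a submodule of $\ell_2\otimes L_2(C)$ on which $U=U^0$. Extended by zero on $H^\perp$, the representation $\pi$ becomes a normal $*$-homomorphism
$$\pi:M\to(C^\infty)^\theta=N^\infty .$$

*Step 3: the expectation.* View $\ell_2\otimes L_2(C)$ as a column of $L_2(C^\infty)$. Replacing $\xi$ by its projection onto $H$, (15) becomes $\limsup_n\mathbb E_n\|\xi^*\pi(g)\eta_1\|_1>0$. This persists when $\eta_1,\xi$ are replaced by sufficiently good $L_2$-approximations $b,b'$ that are bounded and have supports of finite trace. By Cauchy–Schwarz,
$$0<\limsup_n\mathbb E_n\|b'^*\pi(g)b\|_2^2=\limsup_n\mathbb E_n\operatorname{Tr}\big(\pi(g)bb^*\pi(g)^*\,b'b'^*\big).$$
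By the mean ergodic theorem, $\mathbb E_n\,\pi(g)bb^*\pi(g)^*$ converges in $L_2(C^\infty)$ to a positive element commuting with $\pi(M)$, and this element is nonzero. It has a nonzero spectral projection $p\le\pi(1)$ of finite trace.

The formula $\omega(y)=\operatorname{Tr}(py)$ defines a nonzero normal positive functional on $N^\infty$ with $\omega(\pi(x)y)=\omega(y\pi(x))$. Its support $s\le\pi(1)$ commutes with $\pi(M)$, and $\pi(M)s$ lies in the centralizer of $\omega|_{sN^\infty s}$. By Takesaki's theorem [T, Theorem IX.4.2], there is a faithful normal conditional expectation of $sN^\infty s$ onto $\pi(M)s$. Finally, $\pi(M)s\cong Mz$ for a nonzero central projection $z$. ∎

## 7. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Assume (3). Composition with the expectation makes $M_*$ a $1$-complemented subspace of the predual of $(N\oplus N^{\rm op})^\infty$. That predual is isometric to $(N^\infty)_*\oplus_1(N^\infty)_*$, which is $1$-complemented in $M_2(N^\infty)_*\cong(N^\infty)_*$. This proves (2). Clearly (2) implies (1).

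Assume (1). The class of algebras $P$ with $P\preceq N$ is closed under corners, countable direct sums and $P\mapsto P^\infty$. If $e\in M$ is a projection with central support $z$, then $Mz$ is isomorphic to a corner of $(eMe)^\infty$. By a maximality argument, it suffices to find, below each nonzero central projection, a projection $e\neq0$ with $eMe\preceq N$.

By semifiniteness we can choose $e$ so that $eMe$ is of type II$_1$, or is $\mathbb C$, or is $L_\infty[0,1]$. In the first case apply Theorem A, with target $N^\infty$, and shrink $e$. The second case is trivial.

In the third case $L_1[0,1]\hookrightarrow(N^\infty)_*$. Preduals of atomic algebras have the Radon–Nikodým property, so $N^\infty$ has a diffuse summand. By [MU, Lemma 2.3 and the proof of Proposition 2.8], some nonzero normal positive functional on it has diffuse centralizer. This centralizer contains a unital copy of $L_\infty[0,1]$, which is the range of an expectation by Takesaki's theorem. This proves (3).

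Now let $M,N$ be II$_1$ factors. If (3) holds with expectation $E$, the density of $\tau\circ E$ with respect to the semifinite trace commutes with $M$. One of its spectral projections, cut down to one of the two summands, is a nonzero finite projection commuting with $M$. This embeds $M$ into $N^t$ or $(N^{\rm op})^t$. The converse follows from the existence of trace-preserving expectations. ∎

*Proof of Corollary C.*

(1) Injectivity passes from $N$ to every $M\preceq N$. The Fourier algebra of a countable group $G$ is $L(G)_*$, and $L(G)$ is injective exactly when $G$ is amenable. If $M$ is a factor with $M_*$ isomorphic to $R_*$, then $M$ is finite, because $S_1\not\hookrightarrow R_*$ [HRS]. It is thus an injective II$_1$ factor with separable predual, so $M\cong R$ by Connes' theorem [C].

(2) Here $M\cong M^\infty$ and $N\cong N^\infty$. By Theorem B the last two conditions are equivalent, and they make each predual complemented in the other. A properly infinite predual $Y$ contains a complemented copy of $\ell_1(Y)$, so $Y$ is isomorphic to $Y\oplus Y$. Pełczyński's decomposition method now shows that $M_*$ and $N_*$ are isomorphic.

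(3) Popa and Vaes [PV, Corollary B] construct group measure space II$_1$ factors $M_a$, $0<a\le\frac12$, such that $M_a$ embeds into an amplification of $M_b$ only if $a=b$. Group measure space factors are isomorphic to their opposites. By Theorem B, $(M_a)_*\not\hookrightarrow(M_b)_*$ for $a\ne b$.

(4) By [PV, Theorem D] there is a group measure space II$_1$ factor $P$ with separable predual such that every embedding $P\to P^t$ has $t\in\mathbb N$ and is unitarily conjugate to $x\mapsto1\otimes x\in M_t(\mathbb C)\otimes P$. In particular $P\not\cong R$, so $P$ is not injective. Put $M=P^\infty$, and let $N$ be a factor with $N_*$ isomorphic to $M_*$.

The factor $N$ is not of type III by [HS, Theorem 1.1], not finite by [HRS], and not of type I by (1). So $N=Q^\infty$ for a II$_1$ factor $Q$. Since $P\cong P^{\rm op}$, Theorem B gives embeddings $P\subset Q^s\subset P^t$. We may thus assume $1\otimes P\subset Q^s\subset M_t(\mathbb C)\otimes P$. By the Ge–Kadison splitting theorem [GK], $Q^s=B\otimes P$ for a subfactor $B\subset M_t(\mathbb C)$. Hence $N\cong M$.

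(5) Kirchberg [K] proved that a von Neumann algebra is QWEP exactly when its predual is finitely representable in $S_1$ with distortion arbitrarily close to $1$. He also proved that, for II$_1$ factors with separable predual, QWEP is equivalent to embeddability into $R^\omega$. This gives one direction.

Conversely, uniformly bounded distortion gives an isomorphic embedding of $M_*$ into an ultrapower of $S_1$. That ultrapower is the predual of a von Neumann algebra $N$ [R], which is QWEP by Kirchberg's criterion. Theorem B gives $M\preceq N$. QWEP passes to opposites, direct sums, amplifications, corners and ranges of expectations, so $M$ is QWEP. ∎

## References

[C] A. Connes, *Classification of injective factors*, Ann. of Math. 104 (1976).

[CS] E. Christensen, A. M. Sinclair, *Module mappings into von Neumann algebras and injectivity*, Proc. London Math. Soc. 71 (1995).

[CT] A. Connes, M. Takesaki, *The flow of weights on factors of type III*, Tôhoku Math. J. 29 (1977).

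[FK] T. Fack, H. Kosaki, *Generalized s-numbers of τ-measurable operators*, Pacific J. Math. 123 (1986).

[GHZ] C. Gao, J. Huang, Y. Zhu, *Banach isomorphism between separable $L_p$-spaces, $1\le p\ne2<\infty$, associated with hyperfinite type III von Neumann algebras*, arXiv:2611.13507.

[GK] L. Ge, R. Kadison, *On tensor products of von Neumann algebras*, Invent. Math. 123 (1996).

[H] U. Haagerup, *The Grothendieck inequality for bilinear forms on C\*-algebras*, Adv. Math. 56 (1985).

[HM] U. Haagerup, M. Musat, *Classification of hyperfinite factors up to completely bounded isomorphism of their preduals*, arXiv:0706.3463.

[HRS] U. Haagerup, H. P. Rosenthal, F. A. Sukochev, *Banach embedding properties of non-commutative $L^p$-spaces*, Mem. Amer. Math. Soc. 163 (2003).

[HS] J. Huang, F. Sukochev, *$L_p$-spaces, $0<p\ne2<\infty$, associated with type III and semifinite von Neumann algebras are not isomorphic*, arXiv:2610.11055.

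[K] E. Kirchberg, *On non-semisplit extensions, tensor products and exactness of group C\*-algebras*, Invent. Math. 112 (1993).

[MU] M. Martín, Y. Ueda, *On the geometry of von Neumann algebra preduals*, Positivity 18 (2014).

[MV] A. Marrakchi, S. Vaes, *Ergodic states on type III$_1$ factors and ergodic actions*, arXiv:2305.14217.

[O] OpenAI, *Vanishing of higher bounded Hochschild cohomology*, preprint, 2026, github.com/openai/math.

[P] S. Popa, *Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups, I*, Invent. Math. 165 (2006).

[PV] S. Popa, S. Vaes, *W\*-rigidity paradigms for embeddings of II$_1$ factors*, arXiv:2102.01664.

[R] Y. Raynaud, *On ultrapowers of non commutative $L_p$ spaces*, J. Operator Theory 48 (2002).

[T] M. Takesaki, *Theory of Operator Algebras II*, Springer, 2003.

[Te] M. Terp, *$L^p$ spaces associated with von Neumann algebras*, notes, Copenhagen University, 1981.
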